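\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\af}{\mathbb{A}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\GL}{GL}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

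\title[Polarized endomorphisms, complements, and reflection groups]{Polarized endomorphisms of Fano varieties, complements, and reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to quasi-\'etale covers, the log Calabi--Yau pairs $(X,\Delta)$ with $X$ of Fano type that admit a polarized endomorphism. The Cox ring splits into blocks attached to root systems and to complex crystallographic reflection groups, and $\Delta$ is their discriminant. For $X=\pp^n$, we obtain equations for all such boundaries in every dimension, together with normal forms for the endomorphisms. Finally, we answer a question of Moraga, Y\'a\~nez, and Yeong in the negative: a variety may have polarized endomorphisms, none of which preserves a complement.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An endomorphism $f$ of a normal projective variety $X$ is \emph{polarized} if it multiplies the class of some ample divisor by an integer $q\geq 2$. The basic examples are the power maps of toric varieties and the multiplication maps of abelian varieties. A folklore conjecture predicts that every variety of klt type with such an endomorphism is assembled from toric and abelian varieties by fibrations and finite quotients. Among recent results, Yoshikawa proved that a $\qq$-Gorenstein variety with a polarized endomorphism is of Calabi--Yau type~\cite{Yos26}. Jiang and Luo proved that a rationally connected manifold with a Galois polarized endomorphism is toric~\cite{JL26}.

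We say that $f$ \emph{admits a complement} if there is a log Calabi--Yau pair $(X,\Delta)$ with $f^*(K_X+\Delta)=K_X+\Delta$. On $\pp^1$, these pairs are the orbifolds with signatures
\[
(\infty,\infty),\quad (2,2,\infty),\quad (2,2,2,2),\quad (3,3,3),\quad (2,4,4),\quad (2,3,6),
\]
and the endomorphisms are the power, Chebyshev, and Latt\`es maps. In higher dimensions, Moraga, Y\'a\~nez, and Yeong showed that $(X,\Delta)$ is a finite quotient of a toric pair when $X$ is of Fano type and $\Delta$ is reduced~\cite{MYY24a}. For general $\Delta$, they showed that a birational modification of $(X,\Delta)$ is a finite quotient of a toric fibration over an abelian variety~\cite{MYY24b}. These theorems produce a ramified cover. They do not say which pairs occur, even when $X=\pp^n$.

Our main result is a classification of the pairs themselves. It uses two kinds of building blocks. A \emph{Chebyshev block} is the affine space of Weyl invariants on a maximal torus, with its discriminant homogenized by variables $t_1,\dots,t_k$. A \emph{theta block} is the spectrum of a ring of theta functions invariant under a complex crystallographic reflection group, with its branch divisor. A \emph{reflection pair} is a projective torus quotient of the product of $(\af^k,\{t_1\cdots t_k=0\})$ with finitely many blocks (see Definition~\ref{def:pair}).

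\begin{introthm}\label{thm1}
Let $(X,\Delta)$ be a log Calabi--Yau pair with $X$ of Fano type. If $(X,\Delta)$ admits a polarized endomorphism, then it is the quotient of a reflection pair by a finite group acting freely in codimension one. Conversely, every reflection pair is log Calabi--Yau and admits a polarized endomorphism.
\end{introthm}

There is no restriction on the coefficients of $\Delta$, the pair need not be dlt, and no birational modification is made. Every block contributes a fractional coefficient to $\Delta$. So for reduced $\Delta$ we recover~\cite[Theorem 1]{MYY24a}, with a quotient that is quasi-\'etale.

On projective space, very few blocks survive, and we can write down their equations.

\begin{introthm}\label{thm2}
A log Calabi--Yau pair $(\pp^n,\Delta)$ admits a polarized endomorphism if and only if the following holds. There are homogeneous coordinates, consisting of $t_1,\dots,t_k$ with $k\geq 0$ and of some disjoint blocks of further variables, in which $\Delta$ is the sum of $\{t_1\cdots t_k=0\}$ and of one of the following divisors for each block.
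\begin{enumerate}
\item[(A)] Variables $x_1,\dots,x_r$ with $r\geq 1$: for two indices $a,b\leq k$, possibly equal,
\[
\tfrac12\{\Disc_z(t_az^{r+1}+x_1z^r+\dots+x_rz+t_b)=0\}.
\]
\item[(C)] Variables $x_1,\dots,x_r$ with $r\geq 2$: for an index $a\leq k$,
\[
\tfrac12\{\Disc(p)\,p(2)\,p(-2)=0\},\qquad p(z)=t_az^r+x_1z^{r-1}+\dots+x_r.
\]
\item[(S)] The $r+1$ coefficients of a binary form $p$ of degree $r\geq 1$:
\[
\tfrac12\{\Disc(p)=0\}+\textstyle\sum_i\big(1-\frac1{m_i}\big)\{p(c_i)=0\},
\]
where the points $c_i\in\pp^1$ are distinct and $(m_i)$ is $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$, or $(2,3,6)$.
\item[(E)] Variables $y_0,\dots,y_r$ with $r\geq2$: one half of the dual hypersurface of an elliptic normal curve of degree $r+1$.
\item[(Q)] Variables $y_0,y_1,y_2$:
\[
\tfrac12\{y_0y_1y_2(y_0-y_1)(y_0-y_2)(y_1-y_2)=0\}.
\]
\end{enumerate}
Moreover, every polarized endomorphism of the pair has an iterate of the following form, up to composition with a diagonal automorphism of the pair. For some $q\geq2$, it sends each $t_b$ to $t_b^q$. On blocks of types {\rm(A)} and {\rm(C)}, it acts respectively by
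\[
t_a\textstyle\prod(z+z_i)\mapsto t_a^q\prod(z+z_i^q),\qquad
t_a\prod(z+z_i+z_i^{-1})\mapsto t_a^q\prod(z+z_i^q+z_i^{-q}).
\]
On each remaining block, it acts by a homogeneous lift of a Latt\`es map.
\end{introthm}

Here a Latt\`es map is an endomorphism of a finite quotient $\pp^r$ of an abelian variety that is induced by an affine map.

The individual blocks are classical. Chebyshev maps of root systems are due to Veselov~\cite{Ves87} and to Hoffman and Withers~\cite{HW88}, and our homogenization follows the pattern of Vinberg's semigroups~\cite{Vin95}. Invariant theta functions were studied in~\cite{Loo76,BS78,Rai23}. The klt case of Theorem~\ref{thm2}, where there is a single block of type (S), (E), or (Q), follows from~\cite[Theorem 2]{MYY24a} and the classification of smooth quotients of abelian varieties~\cite{KTY82,AL20,AL22}. We use that classification as an input. The new content of Theorems~\ref{thm1} and~\ref{thm2} is that every pair decomposes into blocks, together with the exact rule for joining them.

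Dinh and Sibony proved that commuting endomorphisms of $\pp^n$ with multiplicatively independent degrees are self-coverings of a common orbifold, and they listed the possibilities for $n=2$~\cite{DS02}. Theorem~\ref{thm2} supplies the list of orbifolds in every dimension.

\begin{introcor}\label{cor3}
Let $f_1$ and $f_2$ be commuting endomorphisms of $\pp^n$ whose degrees are at least two and multiplicatively independent. Then both preserve the same boundary from the list of Theorem~\ref{thm2}, and both have the form described there.
\end{introcor}

The last question of~\cite{MYY24a} asks whether a variety with a polarized endomorphism must have one that admits a complement. It was proposed as a route to the folklore conjecture. The answer is negative.

\begin{introthm}\label{thm4}
There are a klt del Pezzo surface and a smooth projective variety, each of which has polarized endomorphisms, but none that admits a complement.
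\end{introthm}

These examples are consistent with the folklore conjecture. We do not address that conjecture for endomorphisms without complements.

\subsection{Sketch of the proof}

The proof of Theorem~\ref{thm1} has three steps. First, we upgrade the birational result of~\cite{MYY24b} to a biregular one: the klt locus of $(X,\Delta)$ is a finite quotient of a torus torsor over an abelian variety (Theorem~\ref{thm:unif}). The tool is the density of backward orbits in the klt locus.

Secondly, we pass to the universal quasi-\'etale cover of $X$, and then to its Cox space, which is simply connected in codimension one. Hence, the uniformizing group is generated by reflections and by one translation for each component of $\lfloor\Delta\rfloor$. Since the Cox ring is factorial, the uniformizing space splits as a product, and each reflection moves only one factor. This produces the blocks away from $\lfloor\Delta\rfloor$.

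Thirdly, we extend the product structure across $\lfloor\Delta\rfloor$ by a highest weight computation (Theorem~\ref{thm:cox}).

For $\pp^n$, all the generators of the Cox ring have degree one. In a Chebyshev block, this forces the sum of the simple coroots to be dominant, which happens only in types $A$ and $C$.

\section{Preliminaries}

The ground field is $\cc$. Boundaries are effective $\qq$-divisors. A projective pair $(X,\Delta)$ is \emph{log Calabi--Yau} if it is log canonical and $K_X+\Delta\sim_\qq0$. We write $X^\circ$ for its klt locus. An open subset is \emph{big} if its complement has codimension at least two. A \emph{reflection} of a complex manifold is a nontrivial automorphism of finite order that fixes a divisor pointwise. The \emph{branch divisor} of a finite quotient is $\sum(1-1/e_E)E$, where $e_E$ is the ramification index over $E$.

A finite surjective morphism $g\colon(Y,\Delta_Y)\to(X,\Delta)$ is \emph{crepant} if $g^*\Delta=\Delta_Y+\Ram(g)$. In this case, log discrepancies are multiplied by ramification indices, so $g^{-1}(X^\circ)=Y^\circ$. A \emph{polarized endomorphism of a pair} is a crepant polarized endomorphism. Being polarized is preserved by equivariant dominant rational maps between projective varieties with surjective endomorphisms~\cite{MZ18}.

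The next lemma is known; compare~\cite{Yos21}.

\begin{lemma}\label{lem:standard}
Let $f$ be a polarized endomorphism of $(X,\Delta)$, where $K_X+\Delta\sim_\qq0$. Then every coefficient of $\Delta$ has the form $1-1/m$ with $m\in\zz_{>0}\cup\{\infty\}$, and the pair is log canonical.
\end{lemma}

\begin{proof}
Write $a(E)=1-{\rm coeff}_E\Delta$. If $f^j(E')=E$ with ramification index $e$, then $a(E')=e\,a(E)$. If some such $E'$ is not a component of $\Delta$, then $a(E)=1/e$. Otherwise, the backward orbit of $E$ is finite, so $(f^j)^*E=q^jE$ for some $j\geq1$, and $a(E)=0$.

The map $f$ lifts to the index one cover, whose boundary is reduced and totally invariant. That pair is log canonical by~\cite{BH14}, and hence so is $(X,\Delta)$.
\end{proof}

We now define the blocks. Let $\Phi$ be an irreducible reduced root system with fundamental weights $\lambda_1,\dots,\lambda_r$, and set $\varrho=\sum\lambda_a$. We write $\mu'\leq\mu$ if $\mu-\mu'$ is a sum of positive roots. Let $\chi_a$ be the sum of the $e^\lambda$ over the Weyl orbit of $\lambda_a$. For a dominant weight $\mu=\sum\mu_a\lambda_a$, the monomial $\chi^\mu=\prod\chi_a^{\mu_a}$ is $e^\mu$ plus lower terms, and these monomials form a basis of the Weyl invariants~\cite[VI, \S3]{Bou}. Thus, the $\chi_a$ identify the quotient of the simply connected torus by the Weyl group with $\af^r$. The branch divisor is $\frac12\{\delta=0\}$, where
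\[
\delta=\prod_{\alpha\in\Phi}(1-e^\alpha)=\sum_{\mu\leq2\varrho}c_\mu\chi^\mu,\qquad c_{2\varrho}\neq0.
\]

\begin{definition}\label{def:cheb}
Fix variables $t_1,\dots,t_k$. A \emph{Chebyshev block} consists of $\Phi$, a tuple $\nu=(\nu_1,\dots,\nu_k)$ of dominant coweights, and variables $x_1,\dots,x_r$. We write $t^{\langle\mu,\nu\rangle}=\prod_bt_b^{\langle\mu,\nu_b\rangle}$ and think of $x_a$ as $t^{\langle\lambda_a,\nu\rangle}\chi_a$. The \emph{discriminant} of the block is
\[
\delta_\nu=\sum_{\mu\leq2\varrho}c_\mu\,t^{\langle2\varrho-\mu,\nu\rangle}x^\mu .
\]
It is a polynomial in $t$ and $x$, and no $t_b$ divides it.
\end{definition}

For an ample line bundle $L$ on an abelian variety $A$, let $L^\times$ be the $\cc^*$-torsor with $\oo(L^\times)=\bigoplus_{d\geq0}H^0(A,L^d)$.

\begin{definition}\label{def:theta}
Let $G$ be a finite group of automorphisms of $L^\times$ that commutes with $\cc^*$ and acts on $\Lie A$ by a nontrivial irreducible representation. Assume that the group of all lifts of $G$ to the universal cover of $L^\times$ is generated by reflections. The associated \emph{theta block} is the cone $C=\Spec\oo(L^\times)^G$, together with the closure $D_C$ of the branch divisor of $L^\times\to C\setminus\{0\}$.
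\end{definition}

\begin{definition}\label{def:pair}
Given Chebyshev blocks $(\Phi_i,\nu_i)$ of ranks $r_i$ and theta blocks $C_j$, set
\begin{equation}\label{eq:cone}
V=\af^k\times\prod_i\af^{r_i}\times\prod_jC_j,\qquad
D=\sum_b\{t_b=0\}+\frac12\sum_i\{\delta_{\nu_i}=0\}+\sum_jD_{C_j}.
\end{equation}
Let $\mathbb{T}\leqslant{\rm Aut}(V,D)$ be the torus that rescales the $t_b$ and the $C_j$ independently, and rescales each variable $x_a$ of the $i$-th block as $t^{\langle\lambda_a,\nu_i\rangle}$.

Let $H\leqslant\mathbb{T}$ be a subtorus and $\eta$ a character of $H$ for which $X=\Proj\bigoplus_{d\geq0}\oo(V)_{d\eta}$ is projective. Assume that a big open subset of $V$ is an $H$-torsor over a big open subset of $X$. Let $\Delta$ be the divisor whose pull-back is $D$. We call $(X,\Delta)$ a \emph{reflection pair}.
\end{definition}

We need the following classification for Theorem~\ref{thm2}.

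\begin{theorem}[\cite{KTY82,AL20,AL22}]\label{thm:smoothquot}
The branch divisors of finite Galois covers $A\to\pp^r$, with $A$ an abelian variety, are exactly the divisors {\rm(S)}, {\rm(E)}, and {\rm(Q)}.
\end{theorem}

The case $r=1$ is classical, and $r=2$ is~\cite{KTY82}. In general, after dividing by its translations, the group has a fixed point~\cite{AL22}. For $r\geq3$, by~\cite{AL20}, it is then $\mu_m^r\rtimes S_r$ acting on $E^r$, or $S_{r+1}$ acting on the kernel of the sum map $E^{r+1}\to E$, for an elliptic curve $E$. The quotients are ${\rm Sym}^r(E/\mu_m)$ and a complete linear system of degree $r+1$ on $E$. These give (S) and (E).

\section{Lifting polarized endomorphisms to torus torsors}

In this section, we describe the klt locus of a pair with a polarized endomorphism. The first lemma is a variant of~\cite[Theorem 3.1]{MYY24a}.

\begin{lemma}\label{lem:lift}
Let $f$ be a polarized endomorphism of a log Calabi--Yau pair $(X,\Delta)$.
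\begin{enumerate}
\item There is a finite Galois crepant cover $(Y,\Delta_Y)$, with $\Delta_Y$ reduced and $K_Y+\Delta_Y\sim0$, such that $f$ lifts to a polarized endomorphism of $(Y,\Delta_Y)$ that is \'etale on $Y^\circ$. We may choose $Y$ to dominate any given finite crepant cover with reduced boundary.
\item A proper closed subset $B\subset X$ with $f^{-1}(B)\subseteq B$ does not meet $X^\circ$. In particular, every point of $X^\circ$ has a Zariski dense backward orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:standard}, the orbifold fundamental group $\Pi$ of $(X^{\rm reg},\Delta)$ is defined. It is finitely generated, and $f$ induces an endomorphism of it. The intersection of all subgroups of index at most $m$ is a normal subgroup of finite index, and every endomorphism of $\Pi$ maps it into itself. So $f$ lifts to an endomorphism $g$ of the corresponding cover $Y$.

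For large $m$, the cover $Y$ dominates the given cover and the index one cover. By~\cite[Theorem 1.5]{GKP16}, we may also assume that every quasi-\'etale cover of $Y^\circ$ is \'etale. This applies to $g\colon Y^\circ\to Y^\circ$ and proves (1).

It suffices to prove (2) on $Y$. The descending chain $g^{-j}(B)$ stabilizes, so $g^{-1}(B)=B$. After iterating, $g$ fixes each component $B_0$ of $B$. If $B_0$ meets $Y^\circ$, then a general point of $B_0$ has $q^{\dim Y}$ preimages, all in $B_0$. But $g|_{B_0}$ has degree $q^{\dim B_0}$, which is a contradiction. Finally, $g$ is open, so the closure of a backward orbit is backward invariant.
\end{proof}

We will use the following observation twice. Let $p\colon Y\to X$ be a surjective morphism of normal projective varieties with connected fibers, equivariant for finite surjective endomorphisms $g$ and $f$. Then
\begin{equation}\label{eq:fibers}
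g(p^{-1}(x))=p^{-1}(f(x))\quad\text{for all }x\in X.
\end{equation}
Indeed, $g$ is open and closed, and $p^{-1}(x)$ is open and closed in the preimage of the connected set $p^{-1}(f(x))$.

Our starting point is the following theorem of Moraga, Y\'a\~nez, and Yeong.

\begin{theorem}[\cite{MYY24b}]\label{thm:MYY}
Let $f$ be a polarized endomorphism of a log Calabi--Yau pair $(X,\Delta)$ with $X$ of klt type. There is a crepant birational log Calabi--Yau pair $(X',\Delta')$ on which an iterate of $f$ induces a finite endomorphism. Furthermore, $(X',\Delta')$ has a finite crepant cover $(Z,\Delta_Z)$, with $\Delta_Z$ reduced, that admits a fibration onto an abelian variety whose general fiber is a toric log Calabi--Yau pair.
\end{theorem}

Let $P\to A$ be a torsor under a torus $T$ over an abelian variety. Let $M$ and $N$ be the lattices of characters and cocharacters of $T$. Each $u\in N_\qq$ defines a \emph{toric valuation} $v_u$ of $\cc(P)$. Its value on a sum of nonzero eigenfunctions of distinct weights $m$ is the least of the numbers $\langle m,u\rangle$.

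\begin{theorem}\label{thm:unif}
In the setting of Theorem~\ref{thm:MYY}, we have $X^\circ=P/G$, where $P$ is a torus torsor over an abelian variety and $G$ is a finite group. The branch divisor is $\Delta|_{X^\circ}$, and every valuation of $\cc(P)$ over a component of $\lfloor\Delta\rfloor$ is toric.
\end{theorem}

\begin{proof}
Let $\Xi$ be the normalized graph of $X\dashrightarrow X'$. Let $B\subset\Xi$ be the union of the exceptional loci of the two projections and of the preimages of the two non-klt loci. It is totally invariant under the induced finite endomorphism. By~\eqref{eq:fibers}, so are its images in $X$ and $X'$. By Lemma~\ref{lem:lift}(2), these images miss the klt loci. Hence $X^\circ\simeq\Xi\setminus B\simeq X'^\circ$, and we may assume that $X=X'$.

Choose $(Y,\Delta_Y)$ and $g$ as in Lemma~\ref{lem:lift}(1), with $Y$ dominating $Z$. Let $\alpha\colon Y\to A$ be the Stein factorization of the map to the abelian variety. Its general fiber is toric, being a finite cover of a toric variety that is \'etale over the torus. The canonical bundle formula~\cite{FG14} shows that $-K_A$ is pseudo-effective. So $A$ is \'etale over the original abelian variety, and is itself abelian.

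The general fibers of $\alpha$ are rational, so $g$ descends to a polarized endomorphism $g_A$ of $A$, which is \'etale. By Lemma~\ref{lem:lift}(2), backward orbits in $A$ are dense. Together with~\eqref{eq:fibers}, this has two consequences. Every component of $\Delta_Y$ dominates $A$. Also, every fiber of $Y^\circ\to A$ is the image of a general one, and so is nonempty and irreducible.

Let $Y_0\subseteq Y^\circ$ be the part over a small dense open subset of $A$, where $\alpha$ is a smooth fibration in tori. The cocharacter lattices of the fibers form a local system $\mathcal{N}$ of vertical vector fields on $Y_0$. It has finite monodromy, because the monodromy preserves a complete fan. A finite surjective map of tori is an isogeny up to translation, so $dg$ preserves $\mathcal{N}_\qq$.

Every point of $Y^\circ$ is the image of a point of $Y_0$ under an iterate of the \'etale map $g$. Therefore, $\alpha$ is smooth on $Y^\circ$, and $\mathcal{N}_\qq$ extends to a local system on $Y^\circ$ that spans the relative tangent bundle everywhere. Enlarging $Y$, we may assume that this local system is trivial.

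A basis of $\mathcal{N}$ now consists of commuting vector fields on $Y^\circ$. They are tangent to the horizontal divisor $\Delta_Y$, so they extend to $Y$. They generate an action of a torus $T$ on $(Y,\Delta_Y)$ over $A$, which is the toric action on a general fiber. Orbits in $Y^\circ$ are open in the irreducible fibers, so each fiber is one orbit. An element of a stabilizer has finite order and acts trivially on that fiber and on $A$. It therefore acts trivially on a tangent space, and is the identity. Thus $P=Y^\circ$ is a $T$-torsor.

The generator of $K_Y+\Delta_Y$ is $T$-invariant, as one sees on a general fiber. So $(Y,\Delta_Y)$ is crepant birational to any smooth toric bundle compactifying $P$, and its log canonical places are toric valuations.
\end{proof}

\section{Cox rings and reflection groups}

In this section, we construct endomorphisms of reflection pairs, and then prove that Cox rings split into blocks.

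\begin{lemma}\label{lem:converse}
Every reflection pair is log Calabi--Yau and admits a polarized endomorphism.
\end{lemma}

\begin{proof}
We construct a finite crepant endomorphism $F$ of $(V,D)$ that multiplies all $\mathbb{T}$-weights by some $q\geq2$.

On $\af^k\times\prod\af^{r_i}$, for any $q\geq 2$, use $t_b\mapsto t_b^q$ and $e^\lambda\mapsto e^{q\lambda}$. This gives
\begin{equation}\label{eq:model}
F^*x_a=x_a^q+\sum_{\mu<q\lambda_a}c'_\mu\,t^{\langle q\lambda_a-\mu,\nu\rangle}x^\mu
\end{equation}
for some constants $c'_\mu$. If we grade $x^\mu$ by the height of $\mu$ and give the $t_b$ degree zero, then the top term is $x_a^q$. So $F$ is finite. It is crepant where $\prod t_b\neq0$, because there it is induced by an isogeny of tori. It is crepant along $\{t_b=0\}$, because $F^*t_b=t_b^q$.

Now consider a theta block. By averaging, choose the origin of $A$ so that the translation parts of $G$ are torsion. Then $L\otimes[-1]^*L^{-1}$ is $G$-invariant in $\Pic^0(A)_\qq$, and so it is torsion. Hence, if $m-1$ is sufficiently divisible, then $[m]$ commutes with $G$ and $[m]^*L\simeq L^{m^2}$. Lift $[m]$ to an \'etale endomorphism $\Psi$ of $L^\times$ of weight $m^2$. We have $g\Psi g^{-1}=\epsilon(g)\Psi$ for a character $\epsilon$ of $G$. Since $m\equiv1$ modulo $|G|$, the iterate $\Psi^{|G|}$ commutes with $G$. It descends to a finite crepant homogeneous endomorphism of $(C,D_C)$. Using the same $m$ and the same iterate for all theta blocks, we obtain $F$.

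The map $F^*$ is a finite endomorphism of $\bigoplus_d\oo(V)_{d\eta}$ that multiplies degrees by $q$. So it defines a polarized endomorphism $f$ of $X$. As $F$ is \'etale along the orbits of the $H$-torsor, $f$ is crepant.

Let $\omega$ be the product of the forms $dt_b/t_b$ and of the invariant volume forms on the tori and on the torsors $L^\times$. A power of $\omega$ descends to a $\mathbb{T}$-invariant form on $V$, and $F$ multiplies it by a constant. The divisor of $\omega$ is $-D$. This is clear where $\prod t_b\neq0$, and the order $o$ along $\{t_b=0\}$ satisfies $o+1=q(o+1)$. Therefore $K_X+\Delta\sim_\qq0$, and we conclude by Lemma~\ref{lem:standard}.
\end{proof}

\begin{theorem}\label{thm:cox}
Let $(X,\Delta)$ be a log Calabi--Yau pair with a polarized endomorphism. Assume that $X$ is of Fano type and that $X^{\rm reg}$ is simply connected. Then the spectrum of the Cox ring of $X$, with the pull-back of $\Delta$, has the form~\eqref{eq:cone}, and the torus $H={\rm Hom}(\Cl(X),\cc^*)$ is contained in $\mathbb{T}$. In particular, $(X,\Delta)$ is a reflection pair.
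\end{theorem}

\begin{proof}
The group $\Cl(X)$ is free of finite rank. The Cox ring $R$ is finitely generated and factorial, and its units are constant~\cite{BCHM10,ADHL15}. A big open subset $V_0\subseteq\Spec R$ is an $H$-torsor over $X^{\rm reg}$. The group $\pi_1(V_0)$ is a quotient of $\pi_1(H)$. It has no nontrivial finite cyclic quotient, because $\oo(V_0)^*=\cc^*$ and $\Pic(V_0)=0$. So $V_0$ is simply connected.

Let $t_1,\dots,t_k\in R$ be the prime elements that define the components of $\lfloor\Delta\rfloor$. Let $U\subseteq V_0$ be the preimage of $X^\circ$, so that $\oo(U)=R[1/\prod t_b]$.

\medskip
\emph{Step 1: the uniformizing group.}
Write $X^\circ=P_0/G$ as in Theorem~\ref{thm:unif}, with $P_0$ a torsor over $A$. The pull-back of $V_0$ to a big open subset of the smooth variety $P_0$ extends to a $G$-equivariant $H$-torsor $P\to P_0$. Line bundles on $P_0$ come from $A$. So $P$ is a torsor over $A$ under a torus $T$ that contains $H$.

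The variety $U$ is a big open subset of $P/G$, and the branch divisor is the pull-back of $\Delta$. A valuation of $\cc(P)$ over $\{t_b=0\}$ is $H$-invariant and is toric on $\cc(P_0)$, so it is toric. Choose one such valuation $v_b=v_{u_b}$, with $u_b\in N_\qq$ normalized by $v_b(t_b)=1$. Then $v_b(t_a)=0$ for $a\neq b$.

Let $\Gamma$ be the group of all lifts of $G$ to the universal cover $\widetilde P$. Automorphisms of $P$ preserve the fibration over $A$ and normalize $T$. Taking linear parts gives a representation with finite image
\[
\rho\colon\Gamma\to\GL(N_\qq)\times\GL(\Lie A).
\]

An element of the inertia group of $v_b$ fixes $u_b$, and it acts trivially on the quotient of $P$ by the one-parameter subgroup in the direction $u_b$. Having finite order, it lies in that subgroup. Hence, a meridian of $\{t_b=0\}$ is represented in $\Gamma$ by the translation
\[
\tau_b=2\pi\ii\,u_b\in\Lie T.
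\]

Let $W\leqslant\Gamma$ be the normal subgroup generated by the reflections. As $V_0$ is simply connected, $\Gamma$ is generated by $W$ and the conjugates of the $\tau_b$. These conjugates lie in $\ker\rho$, so $\rho(\Gamma)=\rho(W)$. Moreover, $\gamma\tau_b\gamma^{-1}$ depends only on $\rho(\gamma)$. Thus
\begin{equation}\label{eq:gen}
\Gamma=W\cdot\langle\tau_1,\dots,\tau_k\rangle .
\end{equation}

The finite group $\rho(W)$ is generated by linear reflections. It has no invariants on $\Lie A$, because $X$ is rationally connected. We obtain decompositions
\[
M_\qq=M_\qq^G\oplus\bigoplus_iM_i,\qquad \Lie A=\bigoplus_{j=1}^\ell\mathfrak{a}_j,
\]
where the $M_i$ and $\mathfrak{a}_j$ are the representations of the irreducible factors of $\rho(W)$. They are absolutely irreducible and pairwise non-isomorphic.

\medskip
\emph{Step 2: splitting the universal cover.}
Let $c\colon M\to\Pic(A)$ classify the torsor $P$. It is $G$-equivariant, its kernel is $\oo(P)^*/\cc^*$, and its cokernel is $\Pic(P)$.

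A reflection that moves $M_i$ acts trivially on $A$. So $c_\qq$ vanishes on $M_i$. The units with weights in $M_i$ therefore define a $G$-equivariant morphism from $P$ to a torus $S_i$ of dimension $\dim M_i$.

Each $\mathfrak{a}_j$ is a sum of images of endomorphisms $\rho(w)-1$, so it is tangent to an abelian subvariety. Let $A_j$ be the quotient of $A$ by the sum of the other subvarieties, and let $L_j$ be a $G$-linearized ample line bundle on $A_j$. By Schur's lemma, the invariant Hermitian forms on $\Lie A$ form a space of dimension $\ell$. Also $\Pic^0(A)^G_\qq=0$. Hence, the $L_j$ form a basis of $\Pic(A)_\qq^G$.

Since $R$ is factorial, $\Pic(P)^G_\qq=\Cl(U)_\qq=0$. So $c_\qq\colon M_\qq^G\to\Pic(A)^G_\qq$ is surjective. Its kernel is spanned by the weights of the invariant units, that is, by the weights of $t_1,\dots,t_k$. After replacing the $L_j$ with powers, we find $m_j\in M^G$ with $c(m_j)\simeq L_j$ as linearized bundles. This gives equivariant morphisms $P\to L_j^\times$. Together, these maps define a $G$-equivariant morphism
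\begin{equation}\label{eq:split}
P\to(\cc^*)^k\times\prod_iS_i\times\prod_jL_j^\times ,
\end{equation}
whose first component is $(t_1,\dots,t_k)$. It is an isogeny both on the tori and on the abelian varieties, so it is finite and \'etale. Therefore
\[
\widetilde P=\cc^k\times\prod_i\widetilde S_i\times\prod_j\widetilde{L_j^\times},
\]
and $\Gamma$ acts on each factor separately.

\medskip
\emph{Step 3: the blocks.}
The fixed locus of an element of $\Gamma$ is the product of its fixed loci on the factors. So a reflection moves exactly one factor. This factor is not $\cc^k$, on which $\Gamma$ acts by translations. Hence $W=\prod W_i\times\prod W'_j$, with one group for each remaining factor.

By~\eqref{eq:gen}, the group $W$ is the kernel of the action of $\Gamma$ on $\cc^k$, and the $\tau_b$ form a basis of $\Gamma/W\simeq\zz^k$. By~\eqref{eq:split}, it follows that $W_i$ is commensurable with $\pi_1(S_i)$, and $W'_j$ with $\pi_1(L_j^\times)$.

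The group $W_i$ acts through a finite group on the quotient of $\widetilde S_i$ by the real span of $\pi_1(S_i)$. So it preserves a translate of that span. There it acts as an irreducible, discrete, cocompact reflection group. By~\cite[VI, \S2]{Bou}, it is the affine Weyl group of an irreducible reduced root system $\Phi_i$. Choosing a special point as the origin, we obtain $\widetilde S_i/W_i=\af^{r_i}$, with coordinates $\chi_{i,a}$.

Next, choose a normal subgroup of finite index of $W'_j$ inside $\pi_1(L_j^\times)$. The corresponding finite \'etale cover of $L_j^\times$ is again the torsor of an ample line bundle on an abelian variety. Thus $\widetilde{L_j^\times}/W'_j=C_j\setminus\{0\}$ for a theta block $C_j$.

It remains to divide by the $\tau_b$. As $\tau_b$ normalizes $W_i$, it sends the origin of $\widetilde S_i$ to a special point. So the component $u_{i,b}$ of $u_b$ is a coweight of $\Phi_i$. Let $\nu_{i,b}$ be the dominant coweight in the Weyl orbit of $-u_{i,b}$. Conjugate coweights are congruent modulo the coroot lattice, so $\tau_b$ multiplies $\chi_{i,a}$ by $\exp(-2\pi\ii\langle\lambda_a,\nu_{i,b}\rangle)$. Similarly, $\tau_b$ multiplies a homogeneous function $\theta$ on $C_j$ by $\exp(2\pi\ii\,v_b(\theta))$, and $v_b(\theta)$ is proportional to the degree of $\theta$. Hence, the functions
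\begin{equation}\label{eq:coords}
x_{i,a}=t^{\langle\lambda_a,\nu_i\rangle}\chi_{i,a}\qquad\text{and}\qquad \hat\theta=\theta\prod_bt_b^{-v_b(\theta)}
\end{equation}
are $\Gamma$-invariant. They are regular on a finite \'etale cover of $P$, so they are algebraic. Together with the $t_b$, they give an isomorphism
\[
P/G\simeq(\cc^*)^k\times\prod_i\af^{r_i}\times\prod_j(C_j\setminus\{0\}).
\]
Under this isomorphism, the branch divisor is the restriction of the divisor $D$ in~\eqref{eq:cone}.

\medskip
\emph{Step 4: extension across $\lfloor\Delta\rfloor$.}
Let $R'=\cc[t,x]\otimes\bigotimes_j\oo(C_j)$, embedded in $\oo(U)$ by~\eqref{eq:coords}. The $C_j$ are normal of dimension at least two, so $R'[1/\prod t_b]=\oo(U)$. Inside this ring, $R$ is defined by the conditions $v_b\geq0$. So to prove $R=R'$, it suffices to show that $v_b$ is the $t_b$-adic valuation of $R'$. Equivalently, we need $v_b(h)=0$ for every nonzero $h\in R'$ that does not involve $t_b$.

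The functions $\hat\theta$, and the $t_a$ with $a\neq b$, are eigenfunctions whose weights vanish on $u_b$. The orbit sums $\chi_{i,a}$ do not depend on the choice of Weyl chamber, so we may choose the chambers with $\nu_{i,b}=-u_{i,b}$. The term $t^{\langle\lambda_a,\nu_i\rangle}e^\lambda$ of $x_{i,a}$ then has value
\[
\langle\lambda_a-\lambda,\nu_{i,b}\rangle\geq0,
\]
with equality for $\lambda=\lambda_a$. Thus $v_b(h)\geq0$.

Now write $h=\sum_\mu h_\mu x^\mu$, where $\mu$ runs over the dominant weights of $\prod\Phi_i$ and the $h_\mu$ do not involve $x$. Choose $\mu$ maximal with $h_\mu\neq0$. The part of $h$ of weight $\mu$ along $\prod\widetilde S_i$ is $h_\mu t^{\langle\mu,\nu\rangle}e^\mu$. It is nonzero and has value zero. So $v_b(h)=0$, and $R=R'$.

Finally, $H$ commutes with $G$, so $\Lie H\subseteq N_\cc^G$ acts trivially on the $\widetilde S_i$. By~\eqref{eq:coords}, we have $H\leqslant\mathbb{T}$. Taking an ample class as $\eta$, we see that $(X,\Delta)$ is a reflection pair.
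\end{proof}

\section{Proof of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By~\cite{Bra21}, the group $\pi_1(X^{\rm reg})$ is finite. The universal cover of $X^{\rm reg}$ extends to a quasi-\'etale Galois cover $X_1\to X$. The variety $X_1$ is of Fano type, and all big open subsets of its smooth locus are simply connected. So the endomorphism lifts to a polarized endomorphism of the pulled back pair $(X_1,\Delta_1)$. By Theorem~\ref{thm:cox}, this is a reflection pair. The converse is Lemma~\ref{lem:converse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Assume that $(\pp^n,\Delta)$ admits a polarized endomorphism, and apply Theorem~\ref{thm:cox}. Here $V=\af^{n+1}$, and $H$ is the group of scalars. Each $C_j$ is a smooth cone, so $\oo(C_j)$ is a polynomial ring on homogeneous generators. These generators, the $t_b$, and the $x_{i,a}$ form a minimal homogeneous system of generators of a standard graded polynomial ring. Hence, they are all linear forms.

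Consider a theta block $C=\Spec\oo(L^\times)^G$ over $A$. Its generators have equal degrees, so $A/G=\pp^r$. The map $L^\times\to A\times_{\pp^r}(C\setminus\{0\})$ is \'etale. Thus $D_C$ is the cone over the branch divisor of $A\to\pp^r$. By Theorem~\ref{thm:smoothquot}, the block has type (S), (E), or (Q).

Consider a Chebyshev block, and set $\sigma=\sum_b\nu_b$. The degree of $x_a$ is $\langle\lambda_a,\sigma\rangle=1$. So $\sigma$ is the sum of the simple coroots. Since $\sigma$ is dominant, every simple root $\alpha_c$ satisfies
\[
\langle\alpha_c,\sigma\rangle=2+\sum_{a\neq c}\langle\alpha_c,\alpha_a^\vee\rangle\geq0 .
\]
Hence, the Dynkin diagram has no branch vertex and no triple edge, and the long root of a double edge is an end vertex. This leaves $A_r$ and $C_r$. Write $\omega_a^\vee$ for the fundamental coweights.

In type $A_r$, we have $\sigma=\omega_1^\vee+\omega_r^\vee$. The two summands belong to $\nu_a$ and $\nu_b$ for some indices $a$ and $b$, possibly equal. The $\chi_j$ are the elementary symmetric functions of $z_0,\dots,z_r$, where $\prod z_i=1$. With $s^{r+1}=t_b/t_a$, we have $x_j=t_as^j\chi_j$. Therefore
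\[
t_a\prod_i(z+sz_i)=t_az^{r+1}+x_1z^r+\dots+x_rz+t_b .
\]
The discriminant of this polynomial is $\pm(t_at_b)^r\delta=\pm\delta_\nu$. This is (A).

In type $C_r$, we have $\sigma=\omega_1^\vee=\nu_a$ for one index $a$. The $\chi_j$ are the elementary symmetric functions of the $w_i=z_i+z_i^{-1}$, and $x_j=t_a\chi_j$. Since $\delta=\pm\prod_{i<j}(w_i-w_j)^2\prod_i(w_i^2-4)$, we obtain (C).

Conversely, (A) and (C) are Chebyshev blocks whose variables have degree one. For a cover $A\to\pp^r$ as in Theorem~\ref{thm:smoothquot}, the pull-back of $\oo(1)$ defines a theta block with $C=\af^{r+1}$. Its group of lifts is generated by reflections, because $\af^{r+1}\setminus\{0\}$ is simply connected. So every pair in the list is a reflection pair, and Lemma~\ref{lem:converse} applies.

We turn to the endomorphisms, with the notation of the proof of Theorem~\ref{thm:cox}. Let $F$ be a homogeneous lift to $V$, of degree $q$. After iterating, $F^*t_b$ is a constant multiple of $t_b^q$ for all $b$. As in Lemma~\ref{lem:lift}, the map $F$ lifts to an \'etale endomorphism of a finite \'etale cover of $P$. So it lifts to an automorphism $\widetilde F$ of $\widetilde P$ with $\widetilde F\Gamma\widetilde F^{-1}\subseteq\Gamma$. Its linear part $\Lambda$ normalizes the finite group $\rho(\Gamma)$, and centralizes it after a further iteration. Then $\Lambda$ is a scalar on each $M_i$ and each $\mathfrak{a}_j$, and it preserves $M_\qq^G$.

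The vector $\Lambda u_b$ is conjugate to $qu_b$. Since $\sigma\neq0$ in each Chebyshev block, the scalar on $M_i$ is $\pm q$, and we may assume that it is $q$. The induced affine map of $\widetilde S_i$ conjugates $W_i$ into itself, so it sends the origin to a special point. Its translation part thus multiplies each $\chi_{i,a}$ by a root of unity and preserves $\delta$. So on the variables $t$ and $x$, the map $F$ agrees with~\eqref{eq:model} up to a diagonal automorphism of the pair. This gives the formulas for (A) and (C).

Finally, $\Lambda^*m_j$ is $G$-invariant, and its image under $c$ is a multiple of $L_j$. So it is a combination of $m_j$ and the weights of the $t_b$. Hence $F^*$ sends each variable of $C_j$ to a monomial in $t$ times a function on $C_j$. The monomial is trivial, because $F$ maps each hyperplane $\{t_b=0\}$ onto itself. So $F$ induces an endomorphism of $C_j$, which covers the map given by an affine map of $\mathfrak{a}_j$.
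\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor3}]
By~\cite{DS02}, there is an orbifold structure on $\pp^n$, with multiplicities $m_E\in\zz_{>0}\cup\{\infty\}$ along finitely many hypersurfaces $E$, of which $f_1$ and $f_2$ are self-coverings. This means that both are crepant for $\Delta=\sum(1-1/m_E)E$. Comparing degrees gives $K_{\pp^n}+\Delta\sim_\qq0$, and the pair is log canonical by Lemma~\ref{lem:standard}. Now apply Theorem~\ref{thm2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm4}]
Let $G\simeq A_5$ be the icosahedral group acting on $\pp^1$. Its binary cover is perfect, and the least degree of a nonconstant invariant form is $12$. The invariant $\varphi$ of degree $12$ has simple zeros. So $h=[\partial_y\varphi:-\partial_x\varphi]$ is a $G$-equivariant endomorphism of degree $11$ (see~\cite{DM89}).

The diagonal action of $G$ on $\pp^1\times\pp^1$ is free in codimension one. Its quotient $X$ is a klt del Pezzo surface, and $h\times h$ descends to a polarized endomorphism of $X$.

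Suppose that some polarized endomorphism of $X$ admits a complement $\Delta$. By Lemma~\ref{lem:standard}, the pull-back of $\Delta$ has coefficients in $[\frac12,1]$, and its bidegree is $(2,2)$. So its support is defined by a squarefree invariant form of bidegree $(a,b)$ with $a,b\leq4$. In the decomposition
\[
{\rm Sym}^a\otimes{\rm Sym}^b=\bigoplus_i{\rm Sym}^{a+b-2i},
\]
every summand has degree less than $12$, so only ${\rm Sym}^0$ contains invariants. Hence, the support is the diagonal. It must then have coefficient $2$, which is a contradiction.

For the smooth example, we use the usual construction of a free action on an abelian variety (compare~\cite{AK57}). Let each subgroup $K\leqslant G$ of prime order act faithfully by translations on an elliptic curve $E$. Let $A$ be the product, over all $K$, of the varieties of $K$-equivariant maps $G\to E$. Then $G$ acts freely on $A$, by permutations of factors composed with $30$-torsion translations. So $X=(A\times\pp^1)/G$ is smooth. The map $[11^2]\times h^4$ commutes with $G$ and is polarized with $q=11^4$. It descends to $X$.

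A complement of $X$ pulls back to a boundary that is numerically trivial on every fiber $A\times\{c\}$. So it is the pull-back of a $G$-invariant divisor of degree $2$ on $\pp^1$. Every $G$-orbit has at least $12$ points, so its coefficients are at most $\frac16$. By Lemma~\ref{lem:standard}, no polarized endomorphism preserves it.
\end{proof}

\section{Examples and Questions}

We close with some instances of the classification and two questions that it leaves open.

\begin{example}
For $n=1$, Theorem~\ref{thm2} returns the six signatures of the introduction. For $n=2$, it gives sixteen types:
\begin{itemize}
\item For $k=3$, the coordinate triangle.
\item For $k=2$, the boundaries with fractional part $\frac12\{x^2=4t_1t_2\}$ or $\frac12\{x^2=4t_1^2\}$.
\item For $k=1$, two blocks (A) of rank one, a block (A) of rank two, a block (C) of rank two, or one of four configurations of concurrent lines of type (S).
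\item For $k=0$, four configurations of a conic with tangent lines, the dual of a smooth cubic, or the six lines (Q).
\end{itemize}
\end{example}

\begin{example}
Every root system occurs in Theorem~\ref{thm1}. Take $k=1$, one Chebyshev block with $\nu_1\neq0$, and $H=\mathbb{T}$. For $\Phi=A_n$ and $\nu_1=\omega_n^\vee$, with $n\geq2$, we obtain the quotient $\pp(1,2,\dots,n+1)$ of $\pp^n$ by $S_{n+1}$. Its boundary is a coordinate hyperplane plus half of the discriminant. For $\Phi=E_8$ and $\nu_1$ the highest coroot, we obtain a boundary on $\pp(1,2,2,3,3,4,4,5,6)$.
\end{example}

\begin{example}
The simple elliptic singularity $z^6=x^2-y^3$, divided by $\mu_6$ acting on $z$, gives the theta block $(\af^2,\frac56\{x^2=y^3\})$. Its scaling action has nontrivial stabilizers along two curves.
\end{example}

By a theorem of Rains~\cite{Rai23}, the variety $\Proj\oo(C)$ is a weighted projective space for every theta block $C$. Because of stabilizers as in the last example, this does not by itself determine $C$.

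\begin{question}
Is every theta block an affine space?
\end{question}

A positive answer would make the underlying variety of every reflection pair toric. Both varieties in Theorem~\ref{thm4} acquire an endomorphism with a complement after a quasi-\'etale cover. This suggests the following amended form of the question of~\cite{MYY24a}.

\begin{question}
Let $X$ be a variety of klt type with a polarized endomorphism. Does some quasi-\'etale cover of $X$ have a polarized endomorphism that admits a complement?
\end{question}

\end{document}
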